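# A Folk Theorem for Three or More Players Who Can Renegotiate

Claude

*Autonomous unpublished manuscript*

**Abstract.** An equilibrium of a repeated game is weakly renegotiation-proof if none of its continuation equilibria strictly Pareto dominates another. Farrell and Maskin (1989) characterized the payoffs of such equilibria for two patient players and showed that the requirement can be severe. We solve the problem for full-dimensional games with three or more players, and find that in the limit the requirement excludes nothing. Under perfect monitoring, every interior feasible and individually rational payoff is renegotiation-proof for patient players, without public randomization or transfers. This remains true if renegotiation needs only one vote more than a majority. The folk theorem also holds for generic public monitoring with enough signals. With one public coin per period and any monitoring structure, renegotiation-proof payoffs fill the Fudenberg–Levine set whenever that set has an interior. Finally, for generic games we determine which strictly individually rational efficient payoffs are attained exactly.

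*Keywords:* repeated games, renegotiation, folk theorem, self-generating sets, imperfect public monitoring

*JEL:* C72, C73

## 1. Introduction

Cooperation in a long relationship rests on threats, and people who can talk to each other may agree to drop a threat that hurts them all. Farrell and Maskin (1989; hereafter FM) and Bernheim and Ray (1989) proposed a minimal test of immunity to such agreements. An equilibrium is *weakly renegotiation-proof* (WRP) if none of its continuation equilibria strictly Pareto dominates another. For two patient players, FM characterized the WRP payoffs, and in many games these fall well short of the folk theorem. To our knowledge, no characterization has been available for general games with more than two players. This paper provides one for games with a full-dimensional payoff set: with three or more patient players, the entire folk theorem survives.

The model is the standard finite repeated game. Mixing probabilities are unobserved, there are no transfers, and the players may renegotiate at no cost after every history. Our test is more demanding than that of FM in two ways. A player who is indifferent is counted as consenting to a change, and we allow changes to be adopted by a supermajority.

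The reason that a third player matters is geometric. Continuation payoffs must be mutually unranked, but their *averages* need not be. The vectors $(0,0,0)$, $(1,3,-1)$ and $(1,-1,3)$ are unranked, yet the average of the last two is $(1,1,1)$. So a lottery can carry the players from a punishment to a position that is better for all of them in expectation, although someone objects to each outcome of the lottery. With two players, this cannot happen at a player's worst continuation payoff. The difficulty is to close the system. Every outcome of every lottery must itself be an equilibrium payoff, all outcomes must be unranked against each other, and the incentive constraints must hold exactly.

We do this by constructing a self-generating set in the sense of Abreu, Pearce and Stacchetti (1990; hereafter APS). The set consists of many small flat tiles, scattered at random near a large two-dimensional disc (Theorem 1). It yields folk theorems for perfect monitoring (Theorem 2), for arbitrary public monitoring with a coin (Theorem 3), and for generic public monitoring (Theorem 4). Theorem 5 treats payoffs that are exactly efficient.

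Mailath and Samuelson (2006, Section 4.6) survey the literature on renegotiation. General results for two players include those of FM, whose sufficiency argument was corrected by Günther, Kuzmics and Salomon (2019), and of Evans and Maskin (1989), who prove that generic games have an efficient WRP equilibrium. Baliga and Evans (2000) add side payments, and Kivinen and Kuzmics (2025) extend the FM characterization to cheap-talk games. The work on more players that we know of concerns particular games. In oligopoly, Farrell (2000) and Aramendía, Larrea and Ruiz (2005) find, under their versions of the requirement, that renegotiation limits collusion among many firms. In multilateral enforcement games with public monitoring, Ali, Miller and Yang (2017) find that it imposes no cost.

Two comparisons locate our contribution. The first is with FM, whose punishments reward the punisher during the punishment. Ours do not have to: a punishment may hurt everyone in the period in which it is played. The second is with Fudenberg, Levine and Maskin (1994; hereafter FLM). We use their method of enforcing actions with continuation payoffs that point into a smooth set. Their sets have interior points and hence contain ranked pairs, whereas ours contain none. We also borrow the steering argument of Blackwell (1956), the jointly controlled lotteries of Aumann and Maschler (1995), and the thinning of a random point set due to Matérn (1960).

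Section 2 gives the model and Section 3 two examples. Section 4 describes cases in which renegotiation does restrict payoffs. Section 5 contains the construction, Section 6 the folk theorems, and Section 7 the result on efficiency. Section 8 works out the examples and Section 9 concludes. Proofs are in the Appendix.

## 2. Model

### 2.1 Stage Game

Each player $i=1,\dots,n$ has a finite action set $A_i$ with $m_i\ge2$ elements. A profile $a\in A=\prod_iA_i$ gives expected payoffs $g(a)\in\mathbb R^n$ and generates a public signal $y$ in a finite set $Y$ with probability $\rho(y|a)$. We extend $g$ and $\rho$ to profiles $\alpha$ of independent mixed actions. Monitoring is *perfect* if $Y=A$ and $y=a$.

Let $g_i^*(\alpha)=\max_{a_i}g_i(a_i,\alpha_{-i})$, and let $\underline v_i=\min_\alpha g_i^*(\alpha)$ be the minmax payoff. Put
$$V=\operatorname{co}g(A),\qquad V^*=\{v\in V: v_i\ge\underline v_i\text{ for all }i\}.$$
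Norms are Euclidean, and interiors are taken in $\mathbb R^n$ unless they are called relative.

### 2.2 The Repeated Game

Players maximize discounted average payoffs with a common discount factor $\delta\in(0,1)$. A *perfect public equilibrium* (PPE) is a profile of strategies that depend only on past signals and form a Nash equilibrium after every public history. Under perfect monitoring this is subgame perfection. For a PPE $\sigma$, let $W(\sigma)$ be the set of its continuation payoffs after all public histories, including the empty history and histories of probability zero.

A profile $\alpha$ and a map $\gamma:Y\to\mathbb R^n$ *decompose* $w$ if, for all $i$ and $a_i$,
$$w_i\ge(1-\delta)g_i(a_i,\alpha_{-i})+\delta\sum_y\rho(y|a_i,\alpha_{-i})\gamma_i(y),\tag{1}$$
with equality when $\alpha_i(a_i)>0$. A set $W$ is *self-generating* if each of its points can be decomposed with $\gamma(Y)\subset W$. We use the following form of the APS theorem: if $W$ is bounded and self-generating, each $w\in W$ is the payoff of a PPE $\sigma$ with $W(\sigma)\subset W$. Conversely, $W(\sigma)$ is self-generating for every PPE $\sigma$.

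### 2.3 Renegotiation

A PPE $\sigma$ is WRP if no point of $W(\sigma)$ exceeds another in every coordinate.

Our positive results use a stronger test. Fix a *quota* $q\in\{1,\dots,n\}$. Call $x\in\mathbb R^n$ *contested* if fewer than $q$ of its coordinates are $\ge0$ and fewer than $q$ are $\le0$. The set $C_q$ of contested vectors is open, excludes $0$, and is invariant under multiplication by nonzero scalars. A linear subspace is *contested* if all its nonzero vectors are.

A PPE $\sigma$ is **$q$-proof** if $w-w'\in C_q$ for all distinct $w,w'\in W(\sigma)$. In words, no switch between distinct continuation payoffs is weakly preferred by $q$ players. Let $E_q(\delta)$ be the set of payoffs of $q$-proof equilibria. Every $q$-proof equilibrium is $n$-proof, and every $n$-proof equilibrium is WRP.

### 2.4 Interpretation

The test applies after the outcome of every lottery is known, so no ranked pair can be hidden inside an expectation. It is also exact. The FLM construction can confine continuation payoffs to a small ball, which makes the gains from renegotiation small, but it does so equally well for two players. What separates three players from two is that these gains can be eliminated.

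Our strategies ignore mixing probabilities. They therefore remain $q$-proof equilibria if those probabilities are observed in addition to the signals.

## 3. Examples

**Example 1: A Seller and Her Buyers.** Player 1 chooses high or low quality. There are one or two buyers, each of whom decides whether to order. Production takes place only if all buyers order. In that case high quality gives every player $2$, while low quality gives the seller $3$ and each buyer $-1$. If there is no production, a buyer who ordered gets $-1$ and everyone else gets $0$. Monitoring is perfect and all minmax payoffs are $0$.

The seller can be disciplined only by stopping production, which benefits nobody. One would expect such a threat to be renegotiated, whatever the number of buyers.

**Example 2: A Partnership with One Bit of Feedback.** Each of three partners works or shirks. Work costs the worker $1$ and gives $1$ to each of the other two. The signal is *good* if all three work and *bad* otherwise.

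Here any incentive to work rewards all three partners after the same signal, which is what renegotiation-proofness forbids.

## 4. Ruling Out Some Renegotiation-Proof Payoffs

We first record three ways in which a folk theorem can fail. The first is FM's necessary condition, whose proof carries over to any monitoring structure.

**Proposition 1.** *Let $n=2$ and let $v$ be a WRP payoff. For each $i$ and $j\ne i$ there is a profile $\alpha$ with $g_i^*(\alpha)\le v_i$ and $g_j(\alpha)\ge v_j$.*

The same argument constrains any number of players who do not randomize.

**Proposition 2.** *Let monitoring be perfect and let $v$ be the payoff of a WRP equilibrium in pure strategies. For each $i$ there are $a\in A$, $w\in V$ and players $j,k\ne i$, possibly equal, such that*
$$g_i^*(a)\le w_i\le v_i,\qquad w_j\le g_j(a),\qquad v_k\le w_k.$$

A low quota removes intertemporal incentives altogether.

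**Proposition 3.** *If $q\le(n+1)/2$, every $q$-proof equilibrium payoff is a Nash equilibrium payoff of the stage game.*

## 5. Constructing Unranked Self-Generating Sets

Fix a quota $q$ and a contested two-dimensional subspace $P$. No such plane exists when $n=2$. When $n\ge3$ and $q=n$, any plane inside $\{x:\sum_ix_i=0\}$ will do.

A **scheme** for $v\in\mathbb R^n$ is a profile $\alpha$ together with a map $x:Y\to\mathbb R^n$ such that, for all $i$ and $a_i$,
$$v_i\ge g_i(a_i,\alpha_{-i})+\sum_y\rho(y|a_i,\alpha_{-i})x_i(y),\tag{2}$$
with equality when $\alpha_i(a_i)>0$. This is the usual rescaling of (1), and it does not involve $\delta$.

Let $\Pi_i(\alpha)$ be the $m_i\times|Y|$ matrix with rows $\rho(\cdot|a_i,\alpha_{-i})$, and put
$$\mathcal N(\alpha)=\{\xi:Y\to\mathbb R^n\ :\ \Pi_i(\alpha)\xi_i=0\text{ for all }i\}.$$
The elements of $\mathcal N(\alpha)$ are lotteries whose mean no player can shift in her own favor. Adding one to $x$ preserves (2).

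We call $\alpha$ **flexible** if it satisfies two conditions.

- **Condition 1.** There is a one-to-one map $\zeta:Y\to\mathbb R\setminus\{0\}$ such that $y\mapsto\zeta(y)e$ belongs to $\mathcal N(\alpha)$ for every $e\in P$.
- **Condition 2.** There are contested subspaces $T(y)$, $y\in Y$, such that $\mathcal N(\alpha)+\prod_yT(y)=(\mathbb R^n)^Y$.

Condition 1 supplies a lottery that can be run at any stakes along any direction of $P$. Condition 2 allows small errors to be corrected exactly.

Finally, $v$ is **surrounded** if for every $\lambda\ne0$ there is a scheme $(\alpha,x)$ for $v$, with $\alpha$ flexible, such that $\lambda\cdot x(y)<0$ for all $y$.

**Theorem 1.** *Suppose $v$ is surrounded. There are a neighborhood $O$ of $v$ and constants $\bar\delta<1$ and $\kappa$ with the following property. For every $v'\in O$ and $\delta\in(\bar\delta,1)$, some $q$-proof equilibrium has payoff $v'$ and has all its continuation payoffs within $\kappa(1-\delta)$ of $v'$.*

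To see the idea, measure continuation payoffs from $v$ in units of $(1-\delta)/\delta$. A scheme then moves the state from $z$ to approximately $z+x(y)$. Since $v$ is surrounded, a greedy choice of schemes keeps the state in a ball of fixed radius.

Now slide that ball over a very large disc in $P$. In the resulting body, any two distant points have a contested difference. We scatter small, well-separated tiles in this body, each parallel to a contested subspace. Their union contains no ranked pair.

The points $z+x(y)$ will usually miss the tiles, so we add the lottery $t\zeta(y)e$, with $e$ tangent to the circle in $P$ at the current position. On a disc of radius $R$, stakes $t$ up to order $\sqrt R$ barely move the state outward. This gives order $\sqrt R$ independent attempts to land next to a suitable tile for every signal at once, while only polynomially many starting positions need to be considered. Some placement of the tiles therefore works from every starting position. Condition 2 turns each near miss into an exact hit.

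## 6. Renegotiation-Proof Folk Theorems

### 6.1 Perfect Monitoring

**Theorem 2.** *Let monitoring be perfect, $n\ge3$, and $\lfloor n/2\rfloor+2\le q\le n$. Every $v\in\operatorname{int}V^*$ is surrounded, for a suitable plane $P$. Consequently each compact subset of $\operatorname{int}V^*$ is contained in $E_q(\delta)$ for all $\delta$ close enough to $1$. If $\operatorname{int}V^*\ne\emptyset$, then $E_q(\delta)$ and the set of WRP payoffs both converge to $V^*$ in Hausdorff distance as $\delta\to1$.*

The quota $q=n$ is admissible for every $n\ge3$. The limit is thus the same as in the folk theorem of Fudenberg and Maskin (1986), where renegotiation is ignored. For odd $n$, Proposition 3 shows that the bound on $q$ cannot be lowered.

### 6.2 Imperfect Public Monitoring

For $\lambda\ne0$, let $k(\lambda)$ be the supremum of $\lambda\cdot v$ over all $v$ that have a scheme with $\lambda\cdot x(y)\le0$ for all $y$. Put
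$$Q=\{v:\lambda\cdot v\le k(\lambda)\text{ for all }\lambda\ne0\}.$$
Fudenberg and Levine (1994, Theorem 3.1) show that every PPE payoff lies in $Q$, and that the PPE payoff set converges to $Q$ if $Q$ has an interior.

To *add a coin* is to replace the signal $y$ by $(y,s)$, where $s=\pm1$ is an independent fair coin. This does not change $Q$, since any scheme can be averaged over $s$.

**Theorem 3.** *Let $n\ge3$, take any monitoring structure, and add a coin. Each compact subset of $\operatorname{int}Q$ is contained in $E_n(\delta)$ for all $\delta$ close enough to $1$. If $\operatorname{int}Q\ne\emptyset$, the WRP payoffs and the PPE payoffs therefore have the same limit.*

Example 2 will show that the coin cannot always be dropped. With enough signals it is generically unnecessary.

**Theorem 4.** *Let $n\ge3$ and suppose that*
$$|Y|\ge m_1+m_2+m_3-1\qquad\text{and}\qquad |Y|\ge m_i+m_j-1\ \text{ for all }i\ne j.$$
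*For all $\rho\in\Delta(Y)^A$ outside a closed null set, and for every payoff function $g$, the conclusions of Theorem 2 hold with $q=n$.*

The second inequality is the number of signals needed for FLM's pairwise full rank condition. The first involves only three players, who may be taken to be those with the fewest actions.

### 6.3 Comparison with FM

FM call a WRP equilibrium *strongly renegotiation-proof* if none of its continuation payoffs is strictly dominated by any WRP payoff. With two players, the WRP payoffs that provide the benchmark may be inefficient.

In the setting of Theorem 2 or 4, with $\operatorname{int}V^*\neq\emptyset$, the benchmark approaches all of $V^*$. Hence, given $\varepsilon>0$ and $\delta$ close enough to $1$, no continuation payoff of a strongly renegotiation-proof equilibrium can be improved by $\varepsilon$ for every player within $V$. Such an improvement would lie in $V^*$, and a nearby WRP payoff would dominate the continuation payoff. We make no claim that strongly renegotiation-proof equilibria exist.

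## 7. Efficient Payoffs

The preceding results approximate the Pareto frontier. We now ask which of its points are attained.

A payoff $v\in V$ is *efficient* if no other $x\in V$ satisfies $x\ge v$. The game has *no ties* if $g_i(a)\ne g_i(a')$ for all $i$ and all $a\ne a'$. Player $i$ is *punishable at $v$* if some $x\in V$ has $x_i<v_i$ and $x_j>v_j$ for some $j$.

**Theorem 5.** *Let monitoring be perfect and $n\ge3$. Suppose the game has no ties and $\operatorname{int}V^*\ne\emptyset$. Let $v$ be efficient, with $v_i>\underline v_i$ for all $i$.*

*(i) If $v$ is not a vertex of $V$, then $v\in E_n(\delta)$ for all $\delta$ close enough to $1$.*

*(ii) If $v=g(a)$ is a vertex, the same conclusion holds provided every player with $g_i^*(a)>g_i(a)$ is punishable at $v$. If this proviso fails, $v\notin E_n(\delta)$ for every $\delta$.*

*Moreover, some efficient payoff belongs to $E_n(\delta)$ for all $\delta$ close enough to $1$.*

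The last statement extends the theorem of Evans and Maskin (1989) to three or more players, for games with $\operatorname{int}V^*\neq\emptyset$.

## 8. The Examples Again

**Example 1.** Suppose there is one buyer. If he orders with probability $\beta$, then $g_1^*=3\beta$ and $g_2\le2\beta$. Proposition 1 gives $v_2\le\frac23v_1$. Feasibility gives $3v_1+v_2\le8$, so no WRP equilibrium gives the buyer more than $16/11$.

Suppose there are two buyers and strategies are pure. Apply Proposition 2 with $i=1$. Individual rationality for the buyers forces $v_1<3$, so there is no production at $a$, and $w_j\le0$ for some buyer $j$. Since $|w_2-w_3|\le1$ on $V$, it follows that $\min(v_2,v_3)\le1$.

Now allow the three players to mix. The set $V$ contains $(0,0,0)$, $(2,2,2)$, $(0,-1,0)$ and $(0,0,-1)$, so $V^*$ has an interior. By Theorem 2, WRP payoffs approach $(2,2,2)$.

**Example 2.** Let $\beta_i$ be the probability that partner $i$ works, and let $j,k$ be the other partners. Work is optimal for $i$ only if
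$$\delta\beta_j\beta_k\,[\gamma_i(\text{good})-\gamma_i(\text{bad})]\ge1-\delta.$$
So if one partner works with positive probability then all do, and $\gamma(\text{good})$ strictly dominates $\gamma(\text{bad})$. The only WRP payoff is $(0,0,0)$, for every $\delta$.

Now add a coin. The proof of Theorem 3 shows that every profile becomes flexible. We check that $v=(s,s,s)$ is surrounded whenever $0<s<1$. Given $\lambda\ne0$, write $\bar\lambda=\sum_i\lambda_i$.

If $\bar\lambda<0$, let everyone shirk and take $x\equiv v$. If $\bar\lambda\ge0$, we may assume $\lambda_1>0$. Let partner 1 work with probability $\beta\in(0,1)$ and let the others work for sure. Put $\mu=1/\beta-\beta$, and choose $\beta$ so that $\mu<1-s$. The vectors
$$x(\text{bad})=(s-2,\ s-1-\beta,\ s-1-\beta),\qquad x(\text{good})=(s-1,\ s-1+\mu,\ s-1+\mu)$$
satisfy (2) with equality, and
$$\lambda\cdot x(\text{bad})=(s-1-\beta)\bar\lambda-(1-\beta)\lambda_1<0,\qquad \lambda\cdot x(\text{good})=(s-1+\mu)\bar\lambda-\mu\lambda_1<0.$$
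A single coin thus takes patient partners from no cooperation to almost full cooperation.

## 9. Conclusion

With three or more patient players who can randomize, weak renegotiation-proofness does not shrink a full-dimensional limit payoff set. Limits on cooperation in such games must come from impatience, from coarse monitoring, from restrictions on strategies, or from a stronger concept such as that of Ray (1994).

Several questions remain. We do not know whether FLM's rank conditions alone suffice without a coin. For even $n\ge4$, our results leave the quota $q=n/2+1$ undecided. We have not characterized the payoffs attainable in pure strategies, or in games of lower dimension. Finally, our equilibria are intricate and require great patience, and it would be useful to know how simple they can be made.

## Appendix

**Proof of Propositions 1 and 2.** Let $\sigma$ be WRP with payoff $v$, and let $W$ be the closure of $W(\sigma)$. No point of $W$ strictly dominates another. Passing to limits in (1) shows that $W$ is self-generating, with pure action profiles if $\sigma$ is pure.

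Fix $i$. Among the points of $W$ with the smallest $i$th coordinate, let $w$ maximize $\sum_{j\ne i}w_j$. Then
$$\text{every }w'\in W\text{ satisfies }w'_j\le w_j\text{ for some }j\ne i.\tag{3}$$
Otherwise $w'$ would either strictly dominate $w$, or agree with $w$ in coordinate $i$ and have a larger sum.

Let $(\alpha,\gamma)$ decompose $w$ with $\gamma(Y)\subset W$. Since $\gamma_i(y)\ge w_i$ for all $y$, (1) gives $g_i^*(\alpha)\le w_i\le v_i$.

If $n=2$, then (3) says that $w_j$ is the largest $j$th coordinate in $W$. The equality in (1) then gives $g_j(\alpha)\ge w_j\ge v_j$, which proves Proposition 1.

For Proposition 2, we have $\alpha=a$ pure and $w=(1-\delta)g(a)+\delta\gamma(a)$. Apply (3) to $\gamma(a)$ to obtain $j$, and to $v$ to obtain $k$. ∎

**Proof of Proposition 3.** A contested vector has at most $q-1$ nonnegative and at most $q-1$ nonpositive coordinates, so $n\le2q-2$. Hence $C_q$ is empty when $q\le(n+1)/2$, and $W(\sigma)$ is a single point. With $\gamma\equiv w$, condition (1) says that $\alpha$ is a stage-game Nash equilibrium with payoff $w$. ∎

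**Proof of Theorem 1.** We construct a nonempty compact set $Z\subset\mathbb R^n$ and a number $\varepsilon>0$ with two properties:

(a) Distinct points of $Z$ have a contested difference.

(b) If $\operatorname{dist}(z,Z)\le\varepsilon$, there is a scheme $(\alpha,x)$ for $v$ with $z+x(y)\in Z$ for all $y$.

*Step 1: Steering into a ball.* By compactness of the unit sphere, there are finitely many schemes $(\alpha^k,x^k)$ for $v$, $k=1,\dots,\ell$, with each $\alpha^k$ flexible, and a number $c>0$, such that for every unit vector $\lambda$ some $k$ satisfies $\lambda\cdot x^k(y)\le-c$ for all $y$. Put
$$M=\max_{k,y}|x^k(y)|\ge c,\qquad r=2M^2/c,\qquad \varepsilon=c/16.$$

Given $b$ with $|b|\le r$, choose $k$ for the direction of $b$, or arbitrarily if $b=0$. Then
$$|b+x^k(y)|^2\le|b|^2-2c|b|+M^2.$$
The right side is convex in $|b|$. It equals $M^2$ at $|b|=0$ and $r^2-3M^2$ at $|b|=r$. Both values are at most $(r-c/2)^2$. Hence
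$$|b+x^k(y)|\le r-8\varepsilon\quad\text{for all }y.\tag{4}$$

*Step 2: Constants.* Let $\zeta^k$ and $T^k(y)$ be given by Conditions 1 and 2 for $\alpha^k$. Rescale so that $|\zeta^k(y)|\ge1$ and $|\zeta^k(y)-\zeta^k(y')|\ge1$ for $y\ne y'$. Let $\bar\zeta=\max_{k,y}|\zeta^k(y)|$.

A surjective linear map between finite-dimensional spaces has a bounded right inverse. So by Condition 2 there is $\Gamma\ge1$ such that, for each $k$, every $f:Y\to\mathbb R^n$ can be written as
$$f=\xi-\tau,\qquad \xi\in\mathcal N(\alpha^k),\qquad \tau(y)\in T^k(y),\qquad \max_y|\tau(y)|\le\Gamma\max_y|f(y)|.\tag{5}$$

Put $h=\varepsilon/(2\Gamma)$. Take a cubic lattice $\Lambda\subset\mathbb R^n$ so fine that every $z$ is within $h$ of a lattice point, and fix such a point $[z]$ for each $z$.

The unit circle of $P$ is a compact subset of the open cone $C_q$. Hence there is $\theta>0$ such that
$$p\in P\setminus\{0\},\ \ |b|\le\theta|p|\quad\Longrightarrow\quad p+b\in C_q.\tag{6}$$
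Put
$$S=2r+2r/\theta+2\varepsilon,\qquad D=2S+2M+2h+1.$$

All these constants are now fixed. Let $J$ be a large integer, to be chosen in Step 4, and define
$$R=\frac{(3D|Y|^2J\bar\zeta)^2}{2\varepsilon},\qquad B(s)=\{p+b:\ p\in P,\ |p|\le R,\ |b|\le s\}.$$

*Step 3: Many well-separated attempts.* For each $k$ there are stakes $t^k_1,\dots,t^k_J\in[D,\,3D|Y|^2J]$ such that the $J|Y|$ numbers $t^k_j\zeta^k(y)$ are pairwise at least $D$ apart.

To see this, choose the stakes one at a time. Numbers with the same $j$ are far enough apart because $t^k_j\ge D$. Each earlier stake, together with a pair $(y,y')$, forbids an interval of length at most $2D$. The forbidden length is less than $2D|Y|^2J$, which is at most the length of the available interval.

For each $u\in\Lambda\cap B(r)$, fix a representation $u=p+b$ as in the definition of $B(r)$. Fix also an index $k=k(u)$ satisfying (4), and a unit vector $e=e(u)\in P$ orthogonal to $p$. Define
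$$u_{j,y}=\big[\,u+x^k(y)+t^k_j\zeta^k(y)e\,\big].$$

By orthogonality and the choice of $R$,
$$|p+t_j^k\zeta^k(y)e|\le\sqrt{R^2+2\varepsilon R}\le R+\varepsilon.$$
Together with (4) and $h\le\varepsilon$, this gives $u_{j,y}\in B(r-4\varepsilon)$. Moreover, for fixed $u$, the $J|Y|$ points $u_{j,y}$ are pairwise at distance at least $D-2M-2h>2S$.

*Step 4: Placing the tiles.* Give the points of $\Lambda$ independent labels, each uniform on the set $\{0\}\cup(\{1,\dots,\ell\}\times Y)$. Call a lattice point a *$(k,y)$-center* if it lies in $B(r-4\varepsilon)$, has label $(k,y)$, and every other lattice point within distance $S$ has label $0$. Distinct centers are more than $S$ apart.

Let $\nu$ be the number of lattice points within distance $S$ of a given lattice point, itself included. For each $(k,y)$, each lattice point of $B(r-4\varepsilon)$ is a $(k,y)$-center with probability
$$\pi=(1+\ell|Y|)^{-\nu}>0.$$
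This number does not depend on $J$.

Say that $j$ *succeeds* for $u$ if $u_{j,y}$ is a $(k(u),y)$-center for every $y$. For fixed $u$, the $J|Y|$ events involved depend on labels in disjoint balls, so they are independent. The probability that no $j$ succeeds for $u$ is therefore
$$(1-\pi^{|Y|})^J.$$
The number of points in $\Lambda\cap B(r)$ is bounded by a polynomial in $J$. By the union bound, for $J$ large there is a labeling under which every $u\in\Lambda\cap B(r)$ has a successful $j$. Fix such a $J$ and such a labeling.

To each $(k,y)$-center $u'$ attach the *tile*
$$\{u'+\tau:\ \tau\in T^k(y),\ |\tau|\le\varepsilon\}.$$
Let $Z$ be the union of the tiles. It is nonempty, compact, and contained in $B(r-3\varepsilon)$.

*Step 5: Verifying (a) and (b).* Distinct points of one tile differ by a nonzero element of a contested subspace. Points of different tiles are more than $S-2\varepsilon=2r+2r/\theta$ apart. Their difference has the form $p+b$ with $p\in P$ and $|b|\le2r$, so $|p|>2r/\theta$ and (6) applies. This proves (a).

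Now let $\operatorname{dist}(z,Z)\le\varepsilon$. Then $u=[z]$ lies in $B(r)$. Take $k=k(u)$, $e=e(u)$, and a successful $j$, and put
$$f(y)=u_{j,y}-z-x^k(y)-t^k_j\zeta^k(y)e.$$
This is the sum of two rounding errors, so $|f(y)|\le2h$. Write $f=\xi-\tau$ as in (5). Then $|\tau(y)|\le2\Gamma h=\varepsilon$. Define
$$x(y)=x^k(y)+t^k_j\zeta^k(y)e+\xi(y).$$
Both added terms belong to $\mathcal N(\alpha^k)$, so $(\alpha^k,x)$ is a scheme for $v$. Also $z+x(y)=u_{j,y}+\tau(y)$, which lies in the tile attached to $u_{j,y}$. This proves (b).

*Step 6: Self-generation.* Properties (a) and (b) are preserved when $Z$ is translated, so we may assume $0\in Z$. Put $\eta=(1-\delta)/\delta$. Suppose that
$$|v'-v|\le\varepsilon/2\qquad\text{and}\qquad \eta\max_{z\in Z}|z|\le\varepsilon/2.$$
We claim that $W=v'+\eta Z$ is self-generating.

Let $w=v'+\eta z$ with $z\in Z$. The point $z'=z/\delta+v'-v$ is within $\varepsilon$ of $z$. By (b), there is a scheme $(\alpha,x)$ for $v$ such that
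$$\gamma(y)=v'+\eta\,(z'+x(y))\in W\quad\text{for all }y.$$
The right side of (1) equals
$$\delta v_i'+(1-\delta)z_i'+(1-\delta)\Big[g_i(a_i,\alpha_{-i})+\sum_y\rho(y|a_i,\alpha_{-i})x_i(y)\Big].$$
By (2), this is at most $\delta v'_i+(1-\delta)(z_i'+v_i)=w_i$, with equality when $\alpha_i(a_i)>0$. This proves the claim.

Since $v'\in W$, the APS theorem gives a PPE with payoff $v'$ and all continuation payoffs in $W$. It is $q$-proof by (a). Its continuation payoffs lie within $\eta\max_{z\in Z}|z|$ of $v'$, which gives the bound in the theorem. ∎

The folk theorems use two lemmas. The first is a test for Condition 2.

**Lemma 1.** *Suppose there is a contested subspace of dimension $d$. Suppose also that for each $i$ there is a set $Y_i\subset Y$ such that the columns of $\Pi_i(\alpha)$ indexed by $Y_i$ span its column space, and that no signal belongs to more than $d$ of the sets $Y_i$. Then $\alpha$ satisfies Condition 2.*

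*Proof.* Let $H$ be an $n\times d$ matrix whose range is the contested subspace. For each $y$, let $H_y$ be an $n\times d$ matrix whose range contains the $i$th coordinate vector whenever $y\in Y_i$. For $s\in[0,1]$, consider the linear map from $\mathcal N(\alpha)\times(\mathbb R^d)^Y$ to $(\mathbb R^n)^Y$ given by
$$(\xi,\omega)\ \longmapsto\ \big(\xi(y)+((1-s)H+sH_y)\,\omega(y)\big)_{y\in Y}.$$

This map is onto when $s=1$. Indeed, given $f$, choose $\tau_i$ supported on $Y_i$ with $\Pi_i(\alpha)\tau_i=\Pi_i(\alpha)f_i$. Then $f-\tau\in\mathcal N(\alpha)$, and $\tau(y)$ lies in the range of $H_y$.

Some maximal minor of the map is therefore a nonzero polynomial in $s$, so the map is onto for all but finitely many $s$. For small $s$, the range of each matrix $(1-s)H+sH_y$ is contested, because $C_q$ is an open cone. Take these ranges as the subspaces $T(y)$. ∎

Following FLM, say that $\alpha$ has *pairwise full rank* if each $\Pi_i(\alpha)$ has rank $m_i$ and the row spaces of any two of these matrices meet only in the span of $\rho(\cdot|\alpha)$. The next lemma is their enforcement argument in our notation.

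**Lemma 2.** *Suppose that, for every $i$ and $a_i$, the profile $(a_i,\alpha_{-i})$ is flexible and has pairwise full rank for all $\alpha_{-i}$ in an open dense set. Then every $v\in\operatorname{int}V^*$ is surrounded.*

*Proof.* Let $G_i$ be the intersection of these open dense sets over $a_i\in A_i$. It is dense. Fix $v\in\operatorname{int}V^*$ and $\lambda\ne0$.

Suppose first that $\lambda$ has two nonzero coordinates, $j$ and $k$. Some pure profile $a$ has $\lambda\cdot g(a)>\lambda\cdot v$. Choose $\alpha=(a_1,\alpha_{-1})$ with $\alpha_{-1}\in G_1$ so close to $a_{-1}$ that $\lambda\cdot g(\alpha)>\lambda\cdot v$. Since each $\Pi_i(\alpha)$ has rank $m_i$, we can choose $x$ satisfying (2) with equality for all actions. The function
$$f(y)=\lambda\cdot x(y)-\lambda\cdot(v-g(\alpha))$$
is orthogonal to $\rho(\cdot|\alpha)$. By pairwise full rank, $f=f_j+f_k$ with $f_j\in\ker\Pi_j(\alpha)$ and $f_k\in\ker\Pi_k(\alpha)$. Subtract $f_j/\lambda_j$ from $x_j$ and $f_k/\lambda_k$ from $x_k$. The result is a scheme with $\lambda\cdot x(y)=\lambda\cdot(v-g(\alpha))<0$ for all $y$.

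Suppose next that $\lambda_i$ is the only nonzero coordinate. Since $\min_\alpha g_i^*(\alpha)<v_i<\max_\alpha g_i^*(\alpha)$, there is $\alpha_{-i}\in G_i$ with $\lambda_i(v_i-g_i^*(\alpha))<0$. Let player $i$ use a pure best reply, and put $x_i\equiv v_i-g_i^*(\alpha)$. For $j\ne i$, use the rank condition to choose $x_j$ satisfying (2) with equality. This scheme has $\lambda\cdot x(y)<0$ for all $y$. ∎

**Proof of Theorem 2.** Let $P$ be the plane spanned by the vectors $(\cos(2\pi i/n))_{i=1}^n$ and $(\sin(2\pi i/n))_{i=1}^n$. A nonzero element of $P$ is a multiple of $(\cos(2\pi i/n-\phi))_i$ for some angle $\phi$. A closed half-circle contains at most $\lfloor n/2\rfloor+1<q$ of $n$ equally spaced points, so $P$ is contested.

We check the hypothesis of Lemma 2. Fix $i$ and $a_i$, and let $\alpha=(a_i,\alpha_{-i})$ with $\alpha_{-i}$ completely mixed.

*Pairwise full rank.* The rows of each $\Pi_j(\alpha)$ are nonzero and have disjoint supports, so they are independent. A vector in the row spaces of both $\Pi_j(\alpha)$ and $\Pi_k(\alpha)$ has the form $u\otimes\alpha_{-j}=u'\otimes\alpha_{-k}$. Summing over all coordinates except the $j$th shows that $u$ is a multiple of $\alpha_j$, as required.

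*Condition 1.* Choose distinct players $j,k\ne i$. Fix nowhere-zero functions $s_j$ on $A_j$ and $s_k$ on $A_k$, each summing to zero. For $y\in Y=A$, put
$$\psi(y_j,y_k)=\frac{s_j(y_j)\,s_k(y_k)}{\alpha_j(y_j)\,\alpha_k(y_k)}.$$
The ratio of the values of $\psi$ at two distinct arguments is a nonconstant rational function of $(\alpha_j,\alpha_k)$. So $\psi$ is one-to-one for all $\alpha_{-i}$ in an open dense set.

For such $\alpha_{-i}$, let $\zeta(y)=\varphi(y_{-jk})\,\psi(y_j,y_k)$. Here $\varphi$ is positive, with values far enough apart in ratio that $\zeta$ is one-to-one. After any unilateral deviation, at least one of $j$ and $k$ still mixes as prescribed. That player's factor has mean zero and is independent of the other actions. Hence $\Pi_l(\alpha)\zeta=0$ for every player $l$.

*Condition 2.* Number the actions of each player other than $i$ as $0,1,\dots$. Arrange these $n-1\ge2$ players in a cycle, and let $j^+$ be the successor of $j$. Define:

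- $Y_i$ to be the set of profiles in which every player other than $i$ plays $0$;
- for $j\ne i$, $Y_j$ to be the set of profiles in which $i$ plays $a_i$, $j^+$ plays $1$, $j$ plays anything, and everyone else plays $0$.

For each player $l$, the columns of $\Pi_l(\alpha)$ indexed by $Y_l$ form a diagonal matrix with positive diagonal. The set $Y_i$ is disjoint from the others. A profile in $Y_j$, $j\neq i$, has at most two players other than $i$ with nonzero actions, and it lies in $Y_l$, $l\ne i$, only if $l^+$ is one of them. So each signal lies in at most two of the sets, and Lemma 1 applies with $d=2$.

By Lemma 2, every $v\in\operatorname{int}V^*$ is surrounded. Cover a compact subset of $\operatorname{int}V^*$ by finitely many of the neighborhoods in Theorem 1 to obtain a common bound on $\delta$. Convergence follows because all PPE payoffs lie in $V^*$, and a convex body is the closure of its interior. ∎

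**Proof of Theorem 3.** Take $q=n$. The hyperplane $L=\{x:\sum_ix_i=0\}$ is contested. Let $P$ be any plane in $L$.

We show that every $\alpha$ is flexible once the coin is added. For Condition 1, take $\zeta(y,s)=s\varphi(y)$ with $\varphi$ positive and one-to-one. For Condition 2, apply Lemma 1 with $d=n-1$, $Y_1=Y\times\{1\}$, $Y_2=Y\times\{-1\}$, and $Y_i=Y\times\{\pm1\}$ for $i\ge3$.

Let $v\in\operatorname{int}Q$ and $\lambda\ne0$. Then $\lambda\cdot v<k(\lambda)$. So some $v'$ with $\lambda\cdot v'>\lambda\cdot v$ has a scheme $(\alpha,x')$ with $\lambda\cdot x'\le0$ at every signal. Then $(\alpha,x'+v-v')$ is a scheme for $v$, and $\lambda\cdot(x'+v-v')<0$ at every signal. Hence $v$ is surrounded. Conclude as in Theorem 2, using the fact that all PPE payoffs lie in $Q$. ∎

**Proof of Theorem 4.** Take $q=n$ and
$$P=\{x:\ x_1+x_2+x_3=0,\ x_l=0\text{ for }l>3\}.$$
Fix disjoint sets $Y_1,Y_2\subset Y$ of sizes $m_1$ and $m_2$.

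For a pure profile $a$ and a set of players $I$, let $M_I(\alpha)$ be the matrix whose rows are $\rho(\cdot|\alpha)$ and the differences
$$\rho(\cdot|a_l',\alpha_{-l})-\rho(\cdot|a_l,\alpha_{-l}),\qquad l\in I,\ a_l'\ne a_l.$$
Its row space is the sum of the row spaces of the $\Pi_l(\alpha)$, $l\in I$. Consider the following requirements.

1. For all $i\ne j$, the rows of $M_{\{i,j\}}(\alpha)$ are independent.
2. The rows of $M_{\{1,2,3\}}(\alpha)$, together with any one vector of the form $\mathbf 1_y$ or $\mathbf 1_y-\mathbf 1_{y'}$ with $y\ne y'$, are independent.
3. For $l=1,2$, the columns of $\Pi_l(\alpha)$ indexed by $Y_l$ form a nonsingular matrix.

Each requirement says that finitely many polynomials in $(\rho,\alpha)$ do not vanish, namely sums of squared maximal minors.

At $\alpha=a$, each matrix is built from the signal distributions at distinct pure profiles, and these distributions can be chosen freely. The matrices in the first two requirements have $m_i+m_j-1$ and $m_1+m_2+m_3-1$ rows, which is at most $|Y|$. So none of the polynomials vanishes identically in $\rho$ at $\alpha=a$. Discard their zero sets, for all $a$. This removes a closed null set of monitoring structures.

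For any remaining $\rho$, the polynomials associated with $a$ are nonzero at $\alpha=a$. Hence, for each $i$, they are nonzero at $(a_i,\alpha_{-i})$ for all $\alpha_{-i}$ in an open dense set.

At such a profile, the first requirement gives pairwise full rank. The second says that $\bigcap_{l\le3}\ker\Pi_l(\alpha)$ is contained in none of the hyperplanes $\{\zeta(y)=0\}$ and $\{\zeta(y)=\zeta(y')\}$. It therefore contains a vector outside their union, which gives Condition 1. The third gives Condition 2, by Lemma 1 with $d=n-1$ and $Y_l=Y$ for $l\ge3$. Now apply Lemma 2 and conclude as in Theorem 2. ∎

**Proof of Theorem 5.** Take $q=n$, and let $I$ be the set of players who are punishable at $v$.

*Punishments.* For $i\in I$, the inequalities that define punishability are strict, so we can choose a witness $x^i\in\operatorname{int}V$. Then $x^i-v\in C_n$. Put $v^i=v+s_i(x^i-v)$, choosing the numbers $s_i\in(0,1]$ one at a time. Take each so small that $v^i\in\operatorname{int}V^*$ and $v^l-v^i\in C_n$ for every $l$ treated earlier. This is possible because $v^l-v\in C_n$ and $C_n$ is open.

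Choose $\varepsilon>0$ such that $v^i_i<v_i-2\varepsilon$ for all $i\in I$. Require also that points in different closed $\varepsilon$-balls around $v$ and the $v^i$ have a contested difference. By Theorems 1 and 2, for $\delta$ close to $1$ there are $n$-proof equilibria $\sigma^i$ with payoffs $v^i$ and with all continuation payoffs within $\varepsilon$ of $v^i$.

*The path.* Let $F$ be the face of $V$ that contains $v$ in its relative interior. Every point of $F$ is efficient, because it has positive weight in some convex combination equal to $v$. Hence distinct points of $F$ have a contested difference.

We use a result of Fudenberg and Maskin (1991), in the form given by Mailath and Samuelson (2006, Lemma 3.7.2). For $\delta$ close to $1$, every point of $V$ is the discounted average payoff of a sequence of pure profiles whose continuation values all lie within $\varepsilon$ of that point. Take such a sequence for $v$. Its continuation values lie in $F$, because $F$ is a face. If $v=g(a)$ is a vertex, take the constant sequence $a$.

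If $v$ is not a vertex, then $F$ has two distinct vertices. Their difference $e$ is contested, and it has no zero coordinate because there are no ties. The points $v\pm se$ lie in $V$ for small $s>0$, so every player is punishable.

*Sufficiency.* Let the players follow the sequence until some period in which a single player departs from it and that player belongs to $I$. If this player is $i$, switch to $\sigma^i$. Ignore all other departures.

A deviation by $i\in I$ gains at most $2(1-\delta)\max_a|g_i(a)|$ and loses at least $\delta\varepsilon$. A player outside $I$ exists only in the vertex case, where by hypothesis she is playing a best reply. So the profile is subgame perfect for $\delta$ close to $1$.

Two distinct continuation payoffs either both lie in $F$, both belong to the same $\sigma^i$, or lie in different balls. In each case their difference is contested. This proves (i) and the first part of (ii).

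*Necessity.* Suppose an $n$-proof equilibrium has the vertex $v=g(a)$ as its payoff. Since $v$ is extreme and there are no ties, $a$ is played for sure in the first period and is followed by the continuation payoff $v$. If $g_i^*(a)>g_i(a)$, then some deviation by $i$ must be followed by a continuation payoff $x$ with $x_i<v_i$. Since $x-v\in C_n$, some $j$ has $x_j>v_j$. So $i$ is punishable.

*Existence.* Take an efficient $v$ that weakly dominates a point of $\operatorname{int}V^*$. Then $v_i>\underline v_i$ for all $i$. If $v$ is not a vertex, use (i). If $v=g(a)$ is a vertex that maximizes every player's payoff on $V$, then $a$ is a Nash equilibrium and (ii) applies.

Otherwise $v$ is a vertex and some $x\in V$ has $x_i>v_i$ for some $i$. For $s\in(0,1)$, choose an efficient $v^s\ge v+s(x-v)$. Then $v^s\ne v$. Every limit point of $v^s$ as $s\to0$ weakly dominates $v$, and so equals $v$. For small $s$, therefore, $v^s$ is strictly individually rational and is not a vertex, and (i) applies to it. ∎
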